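# Quantum unique ergodicity near the walls of the Weyl chamber

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove quantum unique ergodicity for Maass forms whose spectral parameters stay within bounded distance of a wall of the Weyl chamber, on the compact quotients of $\mathrm{SL}_n(\mathbb R)/\mathrm{SO}(n)$ attached to division algebras of prime degree $n\ge 3$. Hecke operators are not used. The result holds for all $o(1)$-quasimodes, and for these it is optimal: it fails as soon as the distance to the walls tends to infinity. The main step classifies the measures that are invariant under one singular flow and arise from an eigenvector of its centralizer.

## 1. Introduction

Sarnak's quantum unique ergodicity problem for locally symmetric spaces [SV2, Problem 6.1] asks whether the mass of a joint eigenfunction of the invariant differential operators spreads out evenly as its eigenvalue grows. For compact quotients of irreducible symmetric spaces of higher rank, the main affirmative result is that of Silberman and Venkatesh. It requires that the eigenfunctions be Hecke eigenfunctions, and that their spectral parameters keep away from the walls of the Weyl chamber.

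Near a wall, quantum limits are a priori invariant only under part of the diagonal group, and the measure classification theorems for that group do not apply. On the other hand, the eigenfunctions have bounded frequency in the directions of a noncompact semisimple subgroup, and their eigenvalue equations in those directions survive in the limit.

This paper shows that these equations replace both the missing invariance and the Hecke operators.

### 1.1. Overview of results

Let $D$ be a central division algebra over $\mathbb Q$ of prime degree $n\ge3$, so that $D\otimes\mathbb R\cong M_n(\mathbb R)$. Let $\Gamma$ be a subgroup of finite index in the group of norm one units of an order $\mathcal O\subset D$. Set
$$G=\mathrm{SL}_n(\mathbb R),\qquad K=\mathrm{SO}(n),\qquad X=\Gamma\backslash G,\qquad Y=X/K.$$
The spaces $X$ and $Y$ are compact. We give them their Haar probability measures.

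A *Maass form* is a joint eigenfunction on $Y$ of the invariant differential operators. It has the same eigenvalues as the function $nak\mapsto a^{\nu+\rho}$ for some $\nu\in\mathbb C^n$ with $\sum\nu_i=0$. This *parameter* is unique up to permutation. We measure its distance to the walls by
$$\operatorname{gap}(\nu)=\min_{i\ne l}|\nu_i-\nu_l|.$$

By *$o(1)$-quasimodes with parameters $\nu^{(j)}$* we mean unit vectors $\varphi_j\in L^2(Y)$ of the following kind. For some $\omega_j\to0$, each $\varphi_j$ is a linear combination of Maass forms whose parameters, suitably ordered, lie within $\omega_j$ of $\nu^{(j)}$. Any sequence of normalized Maass forms is an example.

**Theorem 1.** *Let $|\nu^{(j)}|\to\infty$.*

1. *If $\operatorname{gap}(\nu^{(j)})$ is bounded, then all $o(1)$-quasimodes $\varphi_j$ with these parameters satisfy*
$$\int_Y b\,|\varphi_j|^2\longrightarrow\int_Y b\qquad\text{for every }b\in C(Y).$$
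2. *If $\nu^{(j)}\in i\mathbb R^n$ and $\operatorname{gap}(\nu^{(j)})\to\infty$, then there are $o(1)$-quasimodes with these parameters, defined for large $j$, whose mass concentrates on a compact flat.*

The theorem thus determines the parameters for which quantum unique ergodicity holds for $o(1)$-quasimodes on $Y$. For exact eigenfunctions it has the following consequence.

**Corollary.** *There is a function $R(T)\to\infty$ such that every sequence of normalized Maass forms with $|\nu|\to\infty$ and $\operatorname{gap}(\nu)\le R(|\nu|)$ equidistributes on $Y$. In particular, this holds for every sequence of non-tempered Maass forms with $|\nu|\to\infty$.*

The function $R$ is not effective. We do not decide Sarnak's problem for exact eigenfunctions far from the walls. By part (2), a solution there has to use more than the $o(1)$-quasimode property.

### 1.2. Limit states and their classification

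Suppose that the first $m$ entries of $\nu^{(j)}$ stay at bounded distance from one another and move away from the rest, where $2\le m<n$. Set
$$L=\begin{pmatrix}\mathrm{SL}_m(\mathbb R)&\\&1\end{pmatrix},\qquad a_t=\begin{pmatrix}e^{t(n-m)/n}\,1_m&\\&e^{-tm/n}\,1_{n-m}\end{pmatrix}.$$
These groups commute. The limit of our quasimodes will be an object of the following type.

**Definition.** An *eigensystem* is a separable Hilbert space $\mathcal H$ equipped with

* a unitary representation of $L$ and a unital $*$-representation of $C(X)$, such that $\ell b\ell^{-1}=\ell\cdot b$ for $\ell\in L$ and $b\in C(X)$, and
* a unit vector $v$ such that $\ell\mapsto\langle\ell v,v\rangle$ is an elementary spherical function of $L$.

Its *measure* is the probability measure $\mu$ on $X$ given by $\mu(b)=\langle bv,v\rangle$.

**Theorem 2.** *If the measure of an eigensystem is invariant under the flow $a_t$, then it is the Haar measure.*

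### 1.3. Strategy

Let $\eta$ be an ergodic component of $\mu$. Choose a point at random according to $\eta$, and blur it with Gaussian noise along a horosphere of $a_t$. The information that the blurred point retains depends on the shape of the noise, and so defines a function on the symmetric space of $L$. We show that this function is convex.

If $\eta$ has positive entropy and is not the Haar measure, then the behavior of the function near its infimum singles out a probability measure on the Grassmannians of $\mathbb R^m$. We thereby obtain an $L$-equivariant boundary map.

An eigensystem with a boundary map is induced from a parabolic subgroup of $L$. A virial identity for the Casimir operator then writes $\mu$ as an average of measures invariant under unipotent groups, and Ratner's theorem finishes the argument. Components of zero entropy are excluded separately.

### 1.4. Comparison with other work

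(i) Following Lindenstrauss's work on surfaces [Li], Silberman and Venkatesh [SV1, SV2] proved equidistribution on congruence quotients of our type for non-degenerate sequences of Hecke eigenfunctions, using [EKL]. Without Hecke operators, and again for non-degenerate sequences, Anantharaman and Silberman [AS] proved that quantum limits have a Haar component. For degenerate sequences, Silberman [Si] constructed a lift invariant under a subgroup of the diagonal group.

(ii) The closest result is that of Brooks and Lindenstrauss [BL]. They prove the analogue of Theorem 1(1) for irreducible compact quotients of $\mathbb H\times\mathbb H$ when one partial eigenvalue is bounded, and they suggest extending their work to the setting of [SV2]. Our §5 adapts their entropy argument. They conclude with the measure classification of [Li], in which the second group commutes with the horospherical subgroup of the flow. In a simple group it does not, and §§4, 6 and 7 supply a different argument.

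(iii) Nelson and Venkatesh [NV] apply Ratner's theorem to limits of $L^2$-masses in a fixed representation, by decomposing them into measures with unipotent invariance. We use that technique in §4, with a different source of invariance.

### 1.5. Notation and conventions

We write $(g\cdot b)(x)=b(xg)$, and $Zb$ for the corresponding derivative along $Z\in\mathfrak g$. Lie algebras are denoted by gothic letters and enveloping algebras by $\mathfrak U(\cdot)$. Induction is normalized. The elementary spherical function with parameter $\lambda$ is $\psi_\lambda$. Implied constants may depend on $n$ and $\Gamma$. Parts I and II can be read independently.

# Part I. Microlocal analysis near a wall

The aim of this part is the following lift, which is in the tradition of [Ze, SV1, Si].

**Proposition 3.** *Let $\varphi_j$ be as in Theorem 1(1), and suppose that $|\varphi_j|^2$ converges weakly to a measure $\bar\mu$ on $Y$. Then, for some $2\le m<n$, there is an eigensystem whose measure is invariant under $a_t$ and projects to $\bar\mu$.*

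## 2. The induced model

We pass to subsequences freely and usually omit the index $j$.

### 2.1. Clusters

We may assume that $\nu=\nu^{(j)}$ is the parameter of a Maass form. By unitarity, $\operatorname{Re}\nu$ is bounded and $-\bar\nu$ is a permutation of $\nu$.

After reordering, we may partition $\{1,\dots,n\}$ into intervals so that $\nu_i-\nu_l$ is bounded when $i,l$ lie in the same interval and tends to infinity otherwise. There are at least two intervals. We may assume that the first has length $m\ge2$.

For each interval $I$, let $e_I$ be the corresponding diagonal projection and $t_I$ the mean of $\operatorname{Im}\nu_i$ over $I$. Set $T=\sum_I t_Ie_I$. We may assume that $\nu-iT$ converges to some $\lambda$. For large $j$, the map $z\mapsto-\bar z$ permutes the entries of $\nu$ within each interval. The entries of $\lambda$ therefore sum to zero over each interval.

Let $P=MN$ be the block upper triangular subgroup defined by the partition, let $K_M=K\cap M$, and let $\chi(g)=\prod_I|\det g_I|^{it_I}$ for $g\in M$.

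### 2.2. Sections

Every irreducible unitary representation of $G$ is unitarily induced from the Levi subgroup that centralizes the imaginary part of its infinitesimal character [Kn, Theorem 16.10]. For the Maass forms occurring in $\varphi$, that Levi subgroup lies in $M$ once $j$ is large. By induction in stages, the subrepresentation $\pi\subset L^2(X)$ generated by $\varphi$ has the form
$$\pi\cong\operatorname{Ind}_P^G(\sigma\otimes\chi).$$
Here $\sigma$ is a finite sum of irreducible unitary spherical representations of $M$, each with parameter $\lambda+o(1)$.

We realize $\pi$ on the space of *sections*, that is, functions $s:K\to\sigma$ with $s(k'k)=\sigma(k')s(k)$ for $k'\in K_M$. Then $\varphi$ is a constant section. Its value $w_0$ satisfies
$$\langle\sigma(g)w_0,w_0\rangle\longrightarrow\psi_\lambda(g)\qquad(g\in M).\tag{2.1}$$

The representation $\pi_0=\operatorname{Ind}_P^G\sigma$ acts on the same space. For $Z\in\mathfrak g$,
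$$\pi(Z)s(k)=\pi_0(Z)s(k)+i\operatorname{tr}(k^{-1}TkZ)\,s(k).\tag{2.2}$$
For $b\in C^\infty(X)$, let $\operatorname{Op}(b)$ be multiplication by $b$ followed by orthogonal projection onto $\pi$. Then
$$\|\operatorname{Op}(b)\|\le\|b\|_\infty,\qquad[\pi(Z),\operatorname{Op}(b)]=\operatorname{Op}(Zb).\tag{2.3}$$

### 2.3. Tame sequences

A $j$-dependent section $s$ is *tame* if $\|\pi(u)s\|$ is bounded in $j$ for each $u\in\mathfrak U(\mathfrak k)$. Tame vectors of $\sigma$ are defined in the same way, using $\mathfrak U(\mathfrak k_M)$.

**Lemma 4.** *Tame vectors are preserved by $\sigma(\mathfrak m)$ and $\sigma(M)$. Tame sections are preserved by $\pi_0(\mathfrak g)$, by the operators $\operatorname{Op}(b)$, and by multiplication by $C^\infty(K_M\backslash K)$. The values $s(k)$ of a tame section are tame, uniformly in $k$. Each tame vector $w$ equals $s_w(1)$ for a tame section $s_w$ depending linearly on $w$.*

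*Proof.* The Casimir operators of $\sigma$ and $\pi_0$ are bounded uniformly in $j$. Thus $\|\pi_0(Z)s\|$ is bounded in terms of the norms of $s$ and its first $\mathfrak k$-derivatives, and likewise for $\sigma$. Commuting $Z$ past elements of the enveloping algebra gives the assertions about $\sigma$ and $\pi_0$.

The assertion about $\operatorname{Op}(b)$ follows from (2.3), the one about multiplication from the product rule, and the one about values from the Sobolev lemma on $K$. Finally, trivialize the bundle $K\to K_M\backslash K$ near the base point, and let $s_w$ be $w$ times a fixed cutoff function. ∎

For tame vectors, write $w\approx w'$ if $\|w-w'\|\to0$. This relation is preserved by $\sigma(\mathfrak m)$, because $\|\sigma(Z)w\|^2\le\|w\|\,\|\sigma(Z)^2w\|$.

## 3. Construction of limit states

### 3.1. Localization

Set
$$\mathcal E(b,s)=(\operatorname{Op}(b)s)(1),\qquad\Phi(b)w=\mathcal E(b,s_w).$$
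The next lemma says that $\operatorname{Op}(b)$ is asymptotically a local operator. We do not need the differences $t_I-t_J$ to grow at comparable rates.

**Lemma 5.** *Let $b\in C^\infty(X)$, and let $s$ and $w$ be tame. Then*

1. $\mathcal E(b,s)\approx\Phi(b)s(1)$;
2. $\Phi(Zb)w\approx\sigma(Z)\Phi(b)w-\Phi(b)\sigma(Z)w$ *for $Z\in\mathfrak m$.*

*Proof.* Consider the matrix-valued functions
$$W(k)=k^{-1}Tk-T,\qquad e_J(k)=k^{-1}e_Jk$$
on $K_M\backslash K$. They satisfy
$$e_I\,W(k)\,e_J(k)=(t_J-t_I)\,e_I\,e_J(k).\tag{3.1}$$

Let $\sigma'=\sigma\otimes\delta_P^{1/2}$, extended trivially to $N$. For $Z\in\operatorname{Lie}(P)$ we have $(\pi_0(Z)s)(1)=\sigma'(Z)s(1)$. Apply the commutator identity (2.3) to $s$, evaluate at $1$, and use (2.2). This gives
$$i\,\mathcal E\big(b,\operatorname{tr}(WZ)s\big)=\sigma'(Z)\mathcal E(b,s)-\mathcal E\big(b,\pi_0(Z)s\big)-\mathcal E(Zb,s).\tag{3.2}$$
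Since $W$ is symmetric and traceless, each entry $W_{pq}$ equals $\operatorname{tr}(WZ)$ for some fixed $Z\in\operatorname{Lie}(P)$. Hence $\mathcal E(b,W_{pq}s)$ is bounded for every tame $s$. By (3.1), it follows that $\mathcal E(b,fs)\approx0$ whenever $f$ is an entry of $e_Ie_J(k)$ with $I\ne J$.

These functions $f$ vanish simultaneously only at the base point, and their differentials span the cotangent space there. By Taylor's theorem and a partition of unity, a tame section with $s(1)=0$ is a finite sum $\sum_f fs_f$ with each $s_f$ tame. Thus $\mathcal E(b,s)\approx0$ for such $s$. Applying this to $s-s_{s(1)}$ proves (1).

If $s(1)=0$, then every term on the right of (3.2) is now negligible, so
$$\mathcal E(b,W_{pq}s)\approx0.\tag{3.3}$$
Next, (3.1) with $J=I$ gives
$$e_IWe_I=\sum_{J\ne I}e_IW\cdot e_J(k)e_I,$$
and the factors $e_J(k)e_I$ vanish at the base point. For $Z\in\mathfrak m$, the function $\operatorname{tr}(WZ)$ is a combination of entries of the matrices $e_IWe_I$. By (3.3), the left side of (3.2) is therefore negligible for such $Z$ and *every* tame $s$. Take $s=s_w$ and apply (1) to obtain (2). ∎

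### 3.2. Proof of Proposition 3

We take limits of bounded sequences along a fixed free ultrafilter.

*Equivariance.* For tame $w,w'$ and $g$ in the identity component $M^0$, we claim that
$$\lim\langle\Phi(g\cdot b)\sigma(g)w,\sigma(g)w'\rangle=\lim\langle\Phi(b)w,w'\rangle.\tag{3.4}$$
It suffices to consider $g=\exp(\tau Z)$. The $\tau$-derivative of the inner product on the left is bounded uniformly in $j$ for $\tau$ in a compact interval. It tends to zero pointwise by Lemma 5(2). The claim follows by dominated convergence.

*Positivity.* Given finitely many $b_p\in C^\infty(X)$ and tame vectors $w_p$, put
$$F(k)=\sum_{p,q}\big\langle(\operatorname{Op}(\bar b_qb_p)s_{w_p})(k),\,s_{w_q}(k)\big\rangle.$$
These functions on $K_M\backslash K$ are bounded and equicontinuous as $j$ varies. Let $\theta\in C^\infty(K_M\backslash K)$. By Lemma 5(1) and $K$-equivariance, we have $(\operatorname{Op}(b)\theta s)(k)\approx\theta(k)(\operatorname{Op}(b)s)(k)$ for each $k$ and each tame $s$. Hence
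$$\int_K|\theta|^2F=\Big\|\sum_pb_p\cdot(\theta s_{w_p})\Big\|_{L^2(X)}^2+o(1).$$
Letting $|\theta|^2$ approximate the point mass at the base point, we obtain
$$\lim\sum_{p,q}\langle\Phi(\bar b_qb_p)w_p,w_q\rangle\ge0.\tag{3.5}$$

*The Hilbert space.* Consider symbols $[b,g]$, linear in $b\in C^\infty(X)$, with $g\in M^0$. On their span, define
$$\langle[b,g],[b',g']\rangle=\lim\langle\Phi(\bar b'b)\sigma(g)w_0,\sigma(g')w_0\rangle.$$
This form is positive semidefinite by (3.5). Let $\mathcal H$ be the separated completion, and set $v=[1,1]$.

Multiplication in the first variable is a $*$-representation of $C^\infty(X)$. It extends to $C(X)$, since $c^2-|b|^2$ is the square of a smooth real function when $c>\|b\|_\infty$. By (3.4), the rule $h[b,g]=[h\cdot b,hg]$ defines a compatible unitary action of $M^0$. By (2.1), we have $\langle gv,v\rangle=\psi_\lambda(g)$. It follows that the action is strongly continuous and that $\mathcal H$ is separable.

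The restriction of $\psi_\lambda$ to $L$ is an elementary spherical function, so $(\mathcal H,v)$ is an eigensystem. Since $\lambda$ sums to zero over each interval, $\psi_\lambda(a_t)=1$. Thus $a_tv=v$, and the measure $\mu$ of the eigensystem is invariant under the flow.

Finally, if $b$ is $K$-invariant, then $\operatorname{Op}(b)\varphi$ is a constant section. Hence
$$\bar\mu(b)=\lim\langle\mathcal E(b,\varphi),w_0\rangle=\lim\langle\Phi(b)w_0,w_0\rangle=\mu(b).\qquad∎$$

# Part II. Measure classification

We now prove Theorem 2. In an eigensystem, $v$ is a smooth $\mathrm{SO}(m)$-fixed vector that generates an irreducible representation of $L$. Bounded Borel functions on $X$ act on $\mathcal H$ by the spectral theorem.

If $X'\subset X$ is an $L$-invariant Borel set with $\mu(X')>0$, then $1_{X'}$ commutes with $L$. By Schur's lemma, the normalization of $1_{X'}v$ defines an eigensystem on $1_{X'}\mathcal H$. Its measure is $\mu$ conditioned on $X'$. We refer to this as *restricting to $X'$*.

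## 4. Boundary maps and unipotent invariance

### 4.1. Application of Ratner's theorem

Every subalgebra of $D$ is a division algebra whose dimension divides $n^2$. Since $n$ is prime, the proper subalgebras are $\mathbb Q$ and fields of degree $n$.

**Lemma 6.** *A probability measure on $X$ that is invariant under a nontrivial unipotent one-parameter subgroup is the Haar measure.*

*Proof.* We may assume that the measure is ergodic. By Ratner's theorem [Ra], some right translate of it is the $S$-invariant measure on a closed orbit $\Gamma S$. Here $S$ is a closed connected subgroup that contains a nontrivial unipotent one-parameter subgroup.

Let $\mathbf S$ be the identity component of the Zariski closure of $\Gamma\cap S$ in the $\mathbb Q$-group $\mathrm{SL}_1(D)$. By the Borel density theorem [Mo, 4.7.1], $\mathbf S(\mathbb R)$ contains that unipotent subgroup. Since $D$ has no nonzero nilpotent elements, $\mathbf S$ is reductive. Its derived group is therefore nontrivial and semisimple.

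Let $\mathbf T$ be a maximal $\mathbb Q$-torus of the derived group. Then $\mathbf T(\mathbb Q)$ generates a subfield of degree $n$, and $\mathbf T$ lies in the norm one torus of that field. The Galois group of the normal closure contains an $n$-cycle, which acts irreducibly on the rational character space of this torus. Hence $\dim\mathbf T=n-1$.

A root subsystem of $A_{n-1}$ of full rank is the whole system, so $\mathbf S=\mathrm{SL}_1(D)$. Thus $\operatorname{Lie}(S)$ is normalized by a Zariski dense subgroup of $G$, and $S=G$. ∎

### 4.2. The virial identity

Let $V=\mathbb R^m$, and let $\mathrm{Gr}$ be the space of nonzero proper subspaces of $V$. The group $L$ acts on $\mathrm{Gr}$ on the right, by $V'\cdot\ell=\ell^{-1}V'$.

A *boundary map* for an eigensystem is a unital, positive, $L$-equivariant linear map $\beta$ from $C(\mathrm{Gr})$ to the von Neumann algebra generated by $C(X)$ on $\mathcal H$. That algebra is $L^\infty(X,\mu^*)$ for some $L$-quasi-invariant measure $\mu^*$. A boundary map is thus the same thing as an almost everywhere equivariant measurable map from $X$ to the probability measures on $\mathrm{Gr}$.

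**Proposition 7.** *If an eigensystem has a boundary map, then its measure is the Haar measure.*

*Proof.* The rule $b\otimes f\mapsto b\,\beta(f)$ is a positive equivariant map on $C(X\times\mathrm{Gr})$. Its Stinespring dilation is a covariant representation of $C(X\times\mathrm{Gr})$ and $L$. The image of $v$ there has the same spherical function and the same measure on $X$.

Treating the components of $\mathrm{Gr}$ separately, we may therefore assume that $C(X\times P'\backslash L)$ acts on $\mathcal H$. Here $P'=M'N'$ is a standard maximal parabolic subgroup of $L$.

By the Mackey–Green imprimitivity theorem [Gr], such a representation is induced from a covariant representation $\tau$ of $C(X)$ and $P'$. That is, $\mathcal H$ consists of functions on $L$ with values in the space of $\tau$ satisfying
$$f(p\ell)=\delta_{P'}^{1/2}(p)\,\tau(p)f(\ell),$$
the group $L$ acts by right translation, and $(bf)(\ell)=(\ell\cdot b)f(\ell)$. Smooth vectors are smooth functions [Po]. Hence $v_0=v(1)$ is a smooth vector for $P'$, and
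$$\mu(b)=\int_{\mathrm{SO}(m)}\langle(k\cdot b)v_0,v_0\rangle\,dk.\tag{4.1}$$
By Lemma 6 and (4.1), it suffices to show that $N'$ fixes $v_0$.

Let $Z_i$ be the elementary matrices spanning $\mathfrak n'$, and set $H_0=\sum_i[Z_i,Z_i^t]$. Then $H_0$ is central in $\mathfrak m'$, we have $[H_0,Z_i]=mZ_i$, and the differential of $\delta_{P'}$ is $\operatorname{tr}(H_0\,\cdot\,)$. The Casimir elements for the trace form satisfy
$$\Omega_{\mathfrak l}=\Omega_{\mathfrak m'}-H_0+2\sum_iZ_iZ_i^t.$$

The vector $v$ is an eigenvector of $\Omega_{\mathfrak l}$ with real eigenvalue, and $Z_i^tv=Z_iv$ because $v$ is fixed by $\mathrm{SO}(m)$. Evaluate the eigenvalue equation at $1$. The twist by $\delta_{P'}^{1/2}$ turns $\Omega_{\mathfrak m'}-H_0$ into $\Omega_{\mathfrak m'}$ plus a real constant. Thus $v_0$ is an eigenvector, with real eigenvalue, of the symmetric operator
$$\mathcal L=\tau(\Omega_{\mathfrak m'})+2\sum_i\tau(Z_i)^2.$$
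As in the virial theorem of quantum mechanics, it follows that
$$0=\big\langle[\tau(H_0),\mathcal L]v_0,v_0\big\rangle=-4m\sum_i\|\tau(Z_i)v_0\|^2.\qquad∎$$

## 5. Positive entropy

**Proposition 8.** *If the measure $\mu$ of an eigensystem is invariant under the flow, then $h_\mu(a_1)>0$.*

The proof follows the method of [BL]. We write $L_R$ for the set of $k\exp(H)k'\in L$ with $k,k'\in\mathrm{SO}(m)$ and $H$ diagonal of Euclidean norm at most $R$. This set is stable under inversion, and its elements have operator norm at most $e^R$.

### 5.1. Counting returns

Consider the Bowen ball
$$\mathcal B_N=\{g\in G:\ \|a_{-t}ga_t-1\|\le\tfrac12\text{ for all integers }|t|\le N\}.$$
Its elements and their inverses are bounded, and lie within $O(e^{-N})$ of the block diagonal algebra $\mathcal A=M_m(\mathbb R)\times M_{n-m}(\mathbb R)$. The following Diophantine argument is due to Silberman and Venkatesh [SV2, §4], after Bourgain and Lindenstrauss [BoL].

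**Lemma 9.** *Let $\delta=1/(4n^4)$. For large $N$ and all $x,y\in X$,*
$$\operatorname{vol}\{\ell\in L_{\delta N}:\ x\ell\in y\mathcal B_N\}\ll N^{n-1}.$$

*Proof.* Lift $x$ and $y$ to a fixed compact subset of $G$. Each such $\ell$ satisfies $x\ell\in\gamma y\mathcal B_N$ for some $\gamma\in\Gamma$, and each $\gamma$ contributes volume $O(1)$. We count the $\gamma$ that occur.

Fix one of them, $\gamma_0$. The elements $\gamma_0^{-1}\gamma$ have norm $O(e^{2\delta N})$ and lie within $O(e^{-N+2\delta N})$ of the proper subalgebra $y\mathcal Ay^{-1}$. The $\mathbb Q$-algebra that they generate is spanned by their products of length at most $n^2$. The determinant of any $n^2$ such products, in a basis of $\mathcal O$, is an integer of size $O(e^{-N+2n^4\delta N})$. It therefore vanishes for large $N$.

Thus the $\gamma_0^{-1}\gamma$ are units in a single subfield of $D$. Their logarithmic embeddings lie in a ball of radius $O(N)$ in a space of dimension at most $n-1$. By Northcott's theorem, each unit ball in that space accounts for $O(1)$ units, uniformly in the field. ∎

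### 5.2. An amplifier

Let $\lambda\in\mathbb C^m$, with $\sum\lambda_i=0$, be the parameter of $v$. For a bi-$\mathrm{SO}(m)$-invariant $f\in C_c^\infty(L)$, set $\hat f(z)=\int_Lf\psi_z$ and $f^*(\ell)=\overline{f(\ell^{-1})}$.

**Lemma 10.** *For each integer $R\ge m$ and each real $q\ge1$, there is such an $f$, supported on $L_{Rq+1}$, with $|\hat f(\lambda)|^2\gg R$ and*
$$f^**f=f'+f'',\qquad\|f'\|_1\ll1,\qquad\|f''\|_\infty\ll_Re^{-cq}.$$
*Here $f'$ and $f''$ are supported on $L_{2Rq+2}$, the constant $c>0$ depends only on $m$, and implied constants may depend on $\lambda$.*

*Proof.* Fix $f_0$ supported on $L_1$ with $\hat f_0(\lambda)\ne0$. Put $p_r(z)=\sum_{i=1}^me^{rqz_i}$.

For each $l\ge1$, the numbers $e^{lq\lambda_i}$ have product $1$. By Newton's identities, this product is a fixed polynomial without constant term in $p_l(\lambda),p_{2l}(\lambda),\dots,p_{ml}(\lambda)$. One of these $m$ values is therefore $\gg1$. Summing over $l\le R/m$ gives $\sum_{r\le R}|p_r(\lambda)|^2\gg R$.

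Choose a unit vector $(c_r)_{r\le R}$ proportional to $(\overline{p_r(\lambda)})_{r\le R}$. By the spherical Paley–Wiener theorem [He, Ch. IV, §7], there is an $f$ supported on $L_{Rq+1}$ with $\hat f=\hat f_0\sum_rc_rp_r$. It satisfies $|\hat f(\lambda)|^2\gg R$. The transform of $f^**f$ is
$$\widehat{f_0^**f_0}(z)\sum_{r,r'}c_r\bar c_{r'}\sum_{i,i'}e^{q(rz_i-r'z_{i'})}.$$
The terms with $(r,i)=(r',i')$ give $f'=m\,f_0^**f_0$. In every other term, the linear form $rz_i-r'z_{i'}$ has norm $\gg1$ on the hyperplane $\sum z_i=0$.

Insert those terms into the spherical inversion formula. Its density is a constant multiple of $\prod_{i<l}(z_i-z_l)\tan\big(\pi(z_i-z_l)/2\big)$. In a fixed narrow strip about $\operatorname{Re}z=0$, this density is holomorphic of polynomial growth, $|\psi_{-z}|\le1$, and $\widehat{f_0^**f_0}$ decays rapidly. Shifting the contour separately in each term gives the bound for $f''$. ∎

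### 5.3. Proof of Proposition 8

Suppose that $h_\mu(a_1)=0$. Fix $R$, set $\varepsilon=c\delta/(6R)$, and let $N\to\infty$.

Take a finite partition of $X$ of small diameter. The join of its translates by $a_t$, for integers $|t|\le N$, has entropy $o(N)$, and each of its atoms lies in a set $y\mathcal B_N$. Let $E$ be the union of the atoms of measure at least $e^{-\varepsilon N}$. Then $\mu(E)\ge\frac12$ for large $N$, and $E$ is covered by at most $e^{\varepsilon N}$ sets $y\mathcal B_N$.

Put $v_E=1_Ev$. By Cauchy–Schwarz,
$$|\langle\ell v_E,v_E\rangle|\le\mu(E\cap E\ell)^{1/2}\,\mu(E\cap E\ell^{-1})^{1/2}.$$
Lemma 9 therefore gives
$$\int_{L_{\delta N}}|\langle\ell v_E,v_E\rangle|\,d\ell\le\int_{L_{\delta N}}\mu(E\cap E\ell^{-1})\,d\ell\ll e^{\varepsilon N}N^{n-1}.$$

Apply Lemma 10 with $q=\delta N/(3R)$, and write $fv_E=\int_Lf(\ell)\,\ell v_E\,d\ell$. Since $\langle fv_E,v\rangle=\hat f(\lambda)\mu(E)$, we obtain
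$$R\ll\|fv_E\|^2=\int_L(f'+f'')(\ell)\,\langle\ell v_E,v_E\rangle\,d\ell\ll1+O_R\big(e^{-\varepsilon N}N^{n-1}\big).$$
Thus $R\ll1$, which is false for large $R$. ∎

## 6. Information along horospheres

In this section $\eta$ is any ergodic invariant probability measure for the flow $a_t$.

### 6.1. Leafwise measures

Identify $U=V\otimes\mathbb R^{n-m}$ with the group of matrices $\left(\begin{smallmatrix}1&u\\0&1\end{smallmatrix}\right)$, written additively. Then $a_tua_{-t}=e^tu$, and $L$ acts on $U$ through $V$. The group $U$ acts freely on $X$, since $\Gamma$ has no nontrivial unipotent elements.

Let $\theta_x$ be the leafwise measures of $\eta$ along $U$. These are Radon measures on $U$, defined up to scalars for almost all $x$, that describe the conditional measures of $\eta$ on pieces of the orbits $x\cdot U$. We use the following properties [EL, §§6–7].

* The support of $\theta_x$ contains $0$, and the mass of a ball about $0$ grows at most polynomially in its radius.
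* The measure $\theta_{xa_t}$ is proportional to the image of $\theta_x$ under $u\mapsto e^{-t}u$.
* If almost all $\theta_x$ are point masses, then $h_\eta(a_1)=0$.
* If almost all $\theta_x$ are invariant under a fixed subspace of $U$, then so is $\eta$.

### 6.2. Gaussian observations

Let $\mathcal Q$ be the cone of positive definite quadratic forms on $V$, viewed as symmetric matrices. For $Q\in\mathcal Q$, write $Q[u]=\operatorname{tr}(u^tQu)$.

Let $x$ be a random point with law $\eta$. Let $z\in U$ be an independent Gaussian of *precision* $Q$, meaning that its density is proportional to $e^{-Q[z]/2}$. Set $y=x\cdot z$. Given $y$, the conditional law of $-z$ is proportional to
$$e^{-Q[u]/2}\,d\theta_y(u),\tag{6.1}$$
where $\theta_y$ is the translate of $\theta_x$ by $-z$. This is Bayes' formula, applied on the plaques of arbitrarily long flow boxes for $U$.

For $Q\le Q'$, write $z=z'+z''$ as a sum of independent Gaussians, where $z'$ has precision $Q'$. Set $y'=x\cdot z'$ and
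$$\Delta(Q,Q')=\mathrm I(x;y'\mid y),$$
where $\mathrm I$ denotes conditional mutual information.

There is a second description of $\Delta$. Let $B$ be any real matrix with $B^tB=Q'-Q$, and let $O=Bz+g$, where $g$ is an independent standard Gaussian matrix. We may take $z''=\mathbb E[z\mid O]$. Given $y$, the variables $y'$ and $z''$ determine each other, and $O$ consists of $z''$ together with independent noise. Hence
$$0\le\Delta(Q,Q')=\mathrm I(x;O\mid y)\le\mathrm I(z;O)=\frac{n-m}2\log\frac{\det Q'}{\det Q}.\tag{6.2}$$

For $Q\le Q'\le Q''$, the corresponding variables form a Markov chain $x\to y''\to y'\to y$. The chain rule gives $\Delta(Q,Q'')=\Delta(Q,Q')+\Delta(Q',Q'')$. Any two forms have a common lower bound, so there is a unique function $H$ on $\mathcal Q$ with
$$H(1)=0,\qquad H(Q')-H(Q)=\Delta(Q,Q')\quad\text{for }Q\le Q'.$$
It is continuous by (6.2).

Invariance of $\eta$ under the flow gives $\Delta(e^tQ,e^tQ')=\Delta(Q,Q')$. Thus there is a constant $d\ge0$ with
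$$H(e^tQ)=H(Q)+dt.\tag{6.3}$$
If $d=0$, then $z$ is determined by $y$, and by (6.1) the measures $\theta_x$ are point masses. So $d>0$ whenever $\eta$ has positive entropy.

**Definition.** The *information function* of $\eta$ is
$$\mathcal I_\eta(Q)=H(Q)-\frac dm\log\det Q.$$

It is invariant under scaling, and so descends to the symmetric space $\mathcal S=\mathcal Q/\mathbb R_{>0}$ of $L$. Let $L$ act on $\mathcal Q$ by $Q\cdot\ell=\ell^tQ\ell$, and let $\eta\ell$ denote the right translate of $\eta$. The construction gives
$$\mathcal I_{\eta\ell}(Q\cdot\ell)=\mathcal I_\eta(Q)+\text{constant}.\tag{6.4}$$

### 6.3. Convexity

Let $A_i=B_i^tB_i$ for $i=1,2$, and let $O_i=B_iz+g_i$, with independent noises $g_i$. The $O_i$ are independent given $(x,y)$. The chain rule and (6.2) therefore give
$$H(Q+A_1)+H(Q+A_2)-H(Q)-H(Q+A_1+A_2)=\mathrm I(O_1;O_2\mid y)\ge0.\tag{6.5}$$
If equality holds, then $B_1z$ and $B_2z$ are independent given $y$. To see this, divide the conditional characteristic functions of the $O_i$ by those of the $g_i$.

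**Lemma 11.** *The function $\mathcal I_\eta$ is geodesically convex on $\mathcal S$.*

*Proof.* In a suitable basis, a given geodesic is a line in the flat $\{\operatorname{diag}(e^{s_1},\dots,e^{s_m})\}$. Since $\log\det$ is linear there, it suffices to show that $f(s)=H(\operatorname{diag}(e^{s_i}))$ is convex.

By (6.5), the function $f$ is submodular. By (6.3), it is linear with constant slope in the direction $(1,\dots,1)$. It is familiar from discrete convex analysis [Mu] that such functions are convex. Indeed, both properties survive mollification. For smooth $f$, they say that $\partial_i\partial_lf\le0$ for $i\ne l$ and that the rows of the Hessian sum to zero. The Hessian at a vector $\xi$ is then $-\sum_{i<l}(\partial_i\partial_lf)(\xi_i-\xi_l)^2\ge0$. ∎

### 6.4. The set of minima

**Lemma 12.** *Suppose that $\eta$ has positive entropy and is not the Haar measure. Let $\mathcal Z\subset\mathcal Q$ be the set on which $\mathcal I_\eta$ attains its infimum. Then the endomorphisms $Q^{-1}Q'$ of $V$, for $Q,Q'\in\mathcal Z$, commute with one another.*

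The proof is a variant of the Kac–Bernstein characterization of the Gaussian: a measure that splits as a product in incompatible ways has a Gaussian factor.

*Proof.* We may assume that $\mathcal Z$ is nonempty and, after a change of basis, that $1\in\mathcal Z$. We must show that the elements of $\mathcal Z$ commute. Define a smooth function on $U$ by
$$F_x(\xi)=\log\int_Ue^{\langle\xi,u\rangle-|u|^2/2}\,d\theta_x(u).$$

*Step 1: each $Q\in\mathcal Z$ commutes with the Hessian of $F_x$, for almost all $x$.* Let $c>0$ be distinct from the eigenvalues of $Q$. Put $Q_-=\min(Q,c)$ and $Q_+=\max(Q,c)$. Apply (6.5) at $Q_-$, with $A_1=Q-Q_-$ and $A_2=c-Q_-$. Its left side equals
$$\mathcal I_\eta(Q)+\mathcal I_\eta(c)-\mathcal I_\eta(Q_-)-\mathcal I_\eta(Q_+),$$
which is at most $0$ by minimality. So equality holds in (6.5).

Write $V=V_>\oplus V_<$ according to whether the eigenvalues of $Q$ exceed $c$. The two corresponding components of $z$ are independent given $y$. The Gaussian factor in (6.1) is a product for this decomposition, so $\theta_x$ is a product measure too. Hence the Hessian of $F_x$ commutes, at every point, with the projection onto $V_>\otimes\mathbb R^{n-m}$. Varying $c$ proves the claim.

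*Step 2: a Gaussian direction.* Suppose that $Q,Q'\in\mathcal Z$ do not commute. The third derivative $\mathcal T$ of $F_x$ at any point is a symmetric trilinear form. By Step 1, both $Q$ and $Q'$ may be moved from one of its arguments to another. As in Harrison's theory of the center of a form [Ha], we obtain
$$\mathcal T(QQ'u_1,u_2,u_3)=\mathcal T(u_1,Qu_2,Q'u_3)=\mathcal T(Q'Qu_1,u_2,u_3).$$
Let $V'\ne0$ be the image of $[Q,Q']$, and set $U'=V'\otimes\mathbb R^{n-m}$. We have shown that $\partial_{u'}F_x$ is an affine function for every $u'\in U'$.

Suppose that almost all $\theta_x$ were supported on $(U')^\perp$. Let $B$ be the orthogonal projection onto $V'$. Then $Bz$ would be determined by $y$, so $H(1+B)=H(1)$. Since $d>0$, this would give $\mathcal I_\eta(1+B)<\mathcal I_\eta(1)$, a contradiction.

By ergodicity, almost no $\theta_x$ is supported on $(U')^\perp$. The support contains $0$, so some $\langle u',\cdot\rangle$ with $u'\in U'$ is nonconstant on it. Then $\partial_{u'}^2F_x>0$, and so
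$$\partial_{u'}F_x(\xi)=\langle w,\xi\rangle+c_0\qquad\text{with }w\ne0.$$
By uniqueness of Laplace transforms, the measure $p=e^{-|u|^2/2}\theta_x$ satisfies $\partial_wp=(c_0-\langle u',u\rangle)\,p$ as a distribution. In particular, $\partial_w\theta_x$ is an affine function times $\theta_x$.

*Step 3: invariance.* We conclude by a recurrence argument of the kind used in [KS]. The vectors $w$ for which $\partial_w\theta_x$ is an affine function times $\theta_x$ form a nonzero subspace of $U$. This subspace is unchanged by the flow, hence almost everywhere constant. The same is true of the linear span of the support of $\theta_x$.

Fix a nonzero $w$ in the former subspace, and write $\partial_w\theta_x=(\alpha_x+\Lambda_x)\theta_x$. Here $\alpha_x$ is a scalar and $\Lambda_x$ is a linear form on the span of the support. Both are uniquely determined and measurable in $x$. The scaling property of $\theta_x$ gives
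$$\alpha_{xa_t}=e^t\alpha_x,\qquad\Lambda_{xa_t}=e^{2t}\Lambda_x.$$
By Poincaré recurrence, both vanish almost everywhere. So $\eta$ is invariant under the unipotent group $\mathbb Rw$. By Lemma 6 it is the Haar measure, contrary to hypothesis. ∎

## 7. Proof of Theorem 2

### 7.1. Reductions

Consider the points $x$ whose forward averages under the flow converge to an ergodic measure $\eta_x$. They form a Borel set of full $\mu$-measure that is invariant under the flow and under $L$, and $\eta_{x\ell}=\eta_x\ell$.

Write $\mathcal I_x=\mathcal I_{\eta_x}$. Then $\mathcal I_x(Q)$ is continuous in $Q$. It is Borel in $x$, because conditional mutual information is a Borel function of the joint law.

Divide the points for which $\eta_x$ is not the Haar measure into three invariant Borel sets:

* $X_0$, where $\eta_x$ has zero entropy;
* $X_1$, where it has positive entropy and $\mathcal I_x$ attains its infimum;
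* $X_2$, where it has positive entropy and $\mathcal I_x$ does not attain its infimum.

We must show that each is $\mu$-null. Otherwise, restrict the eigensystem to it. For $X_0$, the resulting measure has zero entropy, contradicting Proposition 8.

For $X_1$ and $X_2$, we construct a boundary map. Proposition 7 then shows that the restricted measure is the Haar measure. This is a contradiction, since the Haar measure is ergodic for the flow and so gives $X_1\cup X_2$ measure zero.

### 7.2. The infimum is attained

For $x\in X_1$, let $\mathcal Z_x\subset\mathcal Q$ be the set of minima of $\mathcal I_x$. If $\mathcal Z_x$ is a single ray $\mathbb R_{>0}Q$, attach to $x$ the probability measure on lines in $V$ that is invariant under the orthogonal group of $Q$.

Otherwise, by Lemma 12, the maps $Q^{-1}Q'$ with $Q,Q'\in\mathcal Z_x$ form a commuting family of diagonalizable endomorphisms, not all scalar. Attach to $x$ the uniform measure on the finite set of their joint eigenspaces.

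This assignment is equivariant by (6.4). It is measurable, since the closed sets $\mathcal Z_x$ admit a dense sequence of measurable selections. It is therefore a boundary map.

### 7.3. The infimum is not attained

For $x\in X_2$, $o\in\mathcal S$ and an integer $r\ge1$, let $p_r(x,o)$ be the point of $\mathcal S$ that minimizes
$$p\longmapsto\mathcal I_x(p)+\operatorname{dist}(p,o)^2/r.$$
For a continuous convex function on a Hadamard space, this minimizer exists, is unique, and is a $1$-Lipschitz function of $o$ [Ba, §2.2]. By Lemma 11, this applies to $\mathcal I_x$. The point $p_r(x,o)$ leaves every compact set as $r\to\infty$, since any limit point would minimize $\mathcal I_x$.

Fix $o$, and write $p_r(x)=p_r(x,o)$. By (6.4) and the Lipschitz property,
$$\operatorname{dist}\big(p_r(x\ell),\,p_r(x)\cdot\ell\big)\le\operatorname{dist}(o,o\cdot\ell).$$
Let $f$ be a continuous function on the visual compactification $\mathcal S\cup\partial\mathcal S$. The two points above stay at bounded distance and tend to infinity, so
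$$f(p_r(x\ell))-f(p_r(x)\cdot\ell)\longrightarrow0.$$

Define $\beta(f)$ to be the weak-$*$ limit of $f\circ p_r$ in $L^\infty(X_2,\mu^*)$ along a free ultrafilter. The map $\beta$ is unital and positive. By dominated convergence, it is equivariant and vanishes on $C_0(\mathcal S)$. It is thus given by an almost everywhere equivariant family of probability measures on $\partial\mathcal S$.

Each point of $\partial\mathcal S$ determines, equivariantly and measurably, a nonempty flag of nonzero proper subspaces of $V$. Pushing forward to the smallest member of that flag gives a boundary map. This completes the proof of Theorem 2. ∎

# Part III. Application to quasimodes

## 8. Equidistribution near the walls

*Proof of Theorem 1(1).* By Proposition 3, every weak limit of the measures $|\varphi_j|^2$ is the projection of the measure of an eigensystem, invariant under the flow. By Theorem 2, that measure is the Haar measure. ∎

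*Proof of the Corollary.* Fix a metric for weak convergence of probability measures on $Y$, and fix $R$. By Theorem 1(1), the distance from $|\varphi|^2$ to the Haar measure tends to zero as $|\nu|\to\infty$, uniformly over normalized Maass forms with $\operatorname{gap}(\nu)\le R$. Now let $R$ grow sufficiently slowly.

A non-tempered parameter has two entries of the form $z$ and $-\bar z$ with $\operatorname{Re}z\neq 0$ bounded, so its gap is bounded. ∎

**Remark.** Part I applies verbatim when $\varphi_j$ lives on a finite cover of $Y$ that varies with $j$, since (2.3) still holds for functions $b$ on $X$. The pushforwards of $|\varphi_j|^2$ to $Y$ therefore equidistribute, whether or not the covers are congruence covers.

## 9. Concentration away from the walls

It remains to prove Theorem 1(2). In this section, $G=NAK$ is the standard Iwasawa decomposition. We order the entries of $\operatorname{Im}\nu$ decreasingly, and we extend functions on $G$ to $\mathrm{GL}_n(\mathbb R)=\mathbb R^\times\times G$ by invariance under scalars.

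### 9.1. Approximate eigenfunctions on $G/K$

Let $E_{pq}$ be the elementary matrices. The Capelli element $C(u)$ is the column determinant of $(E_{pq}-u\delta_{pq})$, with suitable constants added on the diagonal [HU]. It is central in $\mathfrak U(\mathfrak{gl}_n)$, and it acts on a Maass form with parameter $\nu'$ by $\prod_l(\nu'_l-u)$. We claim that
$$C(u)\equiv\prod_l(E_{ll}-\rho_l-u)+\sum_{|S|\le n-2}D_S\prod_{l\in S}(E_{ll}-u)\pmod{\mathfrak U(\mathfrak{gl}_n)\mathfrak k},\tag{9.1}$$
where $S$ runs over subsets of $\{1,\dots,n\}$ and the $D_S\in\mathfrak U(\mathfrak n)$ do not depend on $u$.

Indeed, the elements $E_{pq}-u\delta_{pq}$ satisfy the same commutation relations as the $E_{pq}$. Each index occurs at most twice in each monomial of the determinant. This property is preserved by taking commutators and by replacing a rightmost $E_{qp}$ with $E_{pq}$. A reduced monomial that involves $E_{pq}$ with $p<q$ thus involves neither $E_{pp}$ nor $E_{qq}$. The part of (9.1) not involving $\mathfrak n$ is determined by the eigenvalues of $C(u)$.

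For a fixed $f\in C_c^\infty(NA)$, set $F_f(nak)=a^{\nu+\rho}f(na)$. Let $\Pi_i=\prod_{l\ne i}(\nu_l-\nu_i)$. Since $\operatorname{gap}(\nu)\to\infty$, the identity (9.1) gives
$$\Pi_i^{-1}C(\nu_i)F_f=F_{E_{ii}f}+o(1),\tag{9.2}$$
uniformly, with all functions supported in a fixed compact set.

### 9.2. Descent to $Y$

Let $\Gamma g_*A$ be a compact orbit of $A$; these exist by [PR]. Fix $\varepsilon>0$, and take $f(na)=f_1(n)f_2(a)$, chosen as follows.

First choose $f_2$ so spread out that $\|E_{ii}f_2\|_2\le\varepsilon\|f_2\|_2$ for all $i$. Then $\|F_{E_{ii}f}\|\le\varepsilon\|F_f\|$ in $L^2(G/K)$, and these norms do not depend on $\nu$.

Next choose $f_1$ supported near $1$, and $g_0$ near $g_*$, so that the image of $g_0\operatorname{supp}(f)$ in $Y$ lies within $\varepsilon$ of the flat $\Gamma g_*AK$. By avoiding countably many proper subvarieties, we may arrange that no element $\gamma'=g_0^{-1}\gamma g_0$ with $1\ne\gamma\in\Gamma$ lies in a proper standard parabolic subgroup.

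Set $\mathcal PF(x)=\sum_{\gamma\in\Gamma}F(g_0^{-1}\gamma x)$. With compatible Haar measures, we claim that
$$\|\mathcal PF_h\|=\|F_h\|+o(1)\qquad\text{for each fixed }h\in C_c^\infty(NA).\tag{9.3}$$
After unfolding, the difference of the squared norms is a finite sum over $\gamma\ne1$ of oscillatory integrals with fixed amplitudes. Their phases are $\langle\operatorname{Im}\nu,\log a(\gamma'x)-\log a(x)\rangle$, where $a(\cdot)$ is the Iwasawa projection.

We may assume that $\operatorname{Im}\nu/|\nu|$ converges to a diagonal matrix $T\neq 0$. The differential at the origin of the limiting normalized phase is $k^{-1}Tk-T$, where $k$ is the $K$-component of $\gamma'$. This is nonzero, since $\gamma'$ does not lie in the standard parabolic subgroup defined by $T$. The limiting phase is analytic, so its critical set has measure zero. Integration by parts away from that set proves (9.3).

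### 9.3. Spectral localization

Let $\varphi$ be the normalization of $\mathcal PF_f$. It is supported within $\varepsilon$ of the flat. By (9.2) and (9.3), for large $j$ we have
$$\|C(\nu_i)\varphi\|\le2\varepsilon|\Pi_i|\qquad(1\le i\le n).$$
By Chebyshev's inequality, all but at most $4n\varepsilon$ of $\|\varphi\|^2$ comes from Maass forms whose parameters $\nu'$ satisfy $\big|\prod_l(\nu'_l-\nu_i)\big|\le\sqrt\varepsilon\,|\Pi_i|$ for every $i$. For such $\nu'$, partial fractions give
$$\prod_l\frac{\nu'_l-u}{\nu_l-u}=1+\sum_i\frac{c_i}{\nu_i-u},\qquad|c_i|\le\sqrt\varepsilon.$$
For large $j$, the sum has modulus at most $\frac12$ on each circle $|u-\nu_i|=2n\sqrt\varepsilon$. By the argument principle, each of these circles encloses exactly one entry of $\nu'$. So $\nu'$, suitably ordered, lies within $O(\sqrt\varepsilon)$ of $\nu$.

Project $\varphi$ onto the span of these Maass forms, normalize, and let $\varepsilon$ tend to zero sufficiently slowly with $j$. The resulting functions are $o(1)$-quasimodes with parameters $\nu^{(j)}$, and every weak limit of their masses is supported on the flat. This completes the proof of Theorem 1. ∎
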